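\documentclass[aip,amsmath,amssymb,reprint,onecolumn]{revtex4-1}
\usepackage{amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\ep}{\varepsilon}
\newcommand{\mm}[1]{[\![#1]\!]}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\DD}{\mathfrak{D}}
\newcommand{\XX}{\mathbb{X}}

\begin{document}

\title{Wave action and the quasineutral limit of the multi-species Vlasov-Poisson system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The quasineutral limit of the Vlasov-Poisson system is established for plasmas with mobile ions or a nonuniform background, in the presence of Langmuir oscillations of order-one energy. Because the plasma frequency varies in space, the oscillations reach the Debye scale in finite time. The standard quasineutral model fails. The correct limit is a Hamiltonian system that couples oscillation-center Vlasov equations to conservation of wave action. In one dimension the limit is proved for arbitrary analytic data with bounded velocities. In higher dimensions, with a static magnetic field, it is proved for modulated wavetrains of arbitrary velocity amplitude and sufficiently large, fixed phase speed. No stability condition is needed. The solutions are described up to exponentially small errors on a time interval independent of the Debye length.
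\end{abstract}

\maketitle

\section{Introduction}

Quasineutral models discard the fastest motion supported by the Vlasov-Poisson (VP) system, the Langmuir oscillation. Burby, Kaltsas, Morrison, Tassi, and Throumoulopoulos\cite{BKMTT} found the Hamiltonian structure of the quasineutral Vlasov-Poisson (QNVP) system by restricting to the slow manifold on which this oscillation is absent. A companion paper\cite{Kaltsas} includes mobile ions and the Vlasov-Amp\`ere model. General initial data do not lie on the slow manifold. Ref.\,\onlinecite{BKMTT} closes by suggesting that wave action should be an adiabatic invariant\cite{Kruskal} for such data, and that it might lead to a non-perturbative extension of QNVP. The underlying question is which system really governs a plasma as its Debye length tends to zero.

For electrons on a \emph{uniform frozen} background much is known. Grenier\cite{Grenier} proved that analytic solutions converge to QNVP once the oscillation is removed by a translation in velocity. His theorem has been extended to small rough perturbations\cite{HKI} and to the Vlasov-Maxwell system\cite{GIRR}, and Bian and Grenier\cite{BG} recently treated single-humped Sobolev data in one dimension. Cold electrons were treated by Brenier\cite{Brenier} and Masmoudi\cite{Masmoudi}. For unstable Sobolev data the limit can fail\cite{HKH}. Wherever these works allow oscillations, they use the fact that the plasma frequency is constant. That fact is lost as soon as the ions move or their density varies. Results for nonuniform densities concern cold, well-prepared data\cite{BCGM} or models with no Langmuir oscillation\cite{HKR}. No theorem for warm, ill-prepared data with variable plasma frequency seems to be available, even in one dimension and in the analytic class. The obstacle is the phase mixing found by Dawson\cite{Dawson}. Neighboring oscillators drift out of phase, so the solution develops order-one structure at the Debye scale and has no uniform Sobolev bound.

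This Article identifies the limit in that setting and proves convergence to it. The limit system (Definition \ref{def:limit}) contains two fields that QNVP lacks, the wave vector and the wave action, and it is Hamiltonian (Proposition \ref{prop:ham}). Theorem \ref{thm:slab} proves the limit in one dimension for arbitrary analytic data with bounded velocities, any number of species, and any mass ratios. Theorem \ref{thm:train} proves it for magnetized wavetrains in every higher dimension. Corollary \ref{cor:fail} shows that the standard quasineutral model is not the limit.

Averaged equations of this type are known formally, through Whitham's averaged Lagrangian\cite{Whitham} and its kinetic versions due to Dewar\cite{Dewar} and Dodin and Fisch\cite{DF}; see also Ref.\,\onlinecite{BR}. The contribution here is their rigorous derivation, and the proof that they arise spontaneously from data with no small spatial scales. The argument uses Grenier's decomposition into streams\cite{Grenier,BEH} and formal norms modeled on those of Boutet de Monvel and Kr\'ee\cite{BK}. Analyticity has been used before to justify nonlinear geometric optics and Whitham's equations for wave and Schr\"odinger equations\cite{Lebeau,DS,BKS}, and the idea of outrunning possible instabilities with an exponentially accurate approximation comes from that literature.

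\section{The modulated quasineutral Vlasov-Poisson system\label{sec:model}}

Let $\ep$ denote the ratio of Debye length to field scale length. The plasma is a superposition of streams, labeled by the points $\alpha$ of a space with finite measure $\mu$. Stream $\alpha$ has mass density $\rho_\alpha$, velocity $u_\alpha$, and charge-to-mass ratio $b_\alpha$. The function $b$ takes finitely many values $b_s$, one for each species. Labels will be suppressed, and $\mm{g}=\int g\,d\mu$. Functions of $\alpha$ are bounded and measurable, and every norm includes a supremum over $\alpha$. With the electric field written as $e/\ep$, the VP system is
\begin{equation}\label{VP}
\begin{gathered}
\partial_t\rho+\nabla\cdot(\rho u)=0,\qquad \partial_tu+u\cdot\nabla u=b\,(e/\ep+Bu),\\
\ep\,\partial_te+Qj=0,\qquad \ep\,\nabla\cdot e=\sigma,\qquad e=Qe,
\end{gathered}
\end{equation}
where $\sigma=\mm{b\rho}+\sigma_0$, $j=\mm{b\rho u}$, and $\sigma_0(x)$ is a frozen background charge, possibly zero. Two geometries are considered.
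\begin{itemize}
\item If $d=1$ the domain is $\XX=\mathbb{R}$, with $Q=1$ and $B=0$.
\item If $d\geq2$ the domain is $\XX=\mathbb{T}^d$, where $\mathbb{T}=\mathbb{R}/2\pi\mathbb{Z}$. Then $Q=\nabla\Delta^{-1}\nabla\cdot$ projects onto gradients, and the skew matrix $B(x)$ is a closed magnetic two-form.
\end{itemize}
A function is called \emph{analytic} if it extends to a bounded holomorphic function on a complex neighborhood of its domain of uniform width. Both $\sigma_0$ and $B$ are assumed analytic.

\begin{remark}
The distributions $f_s=\int_{b=b_s}\rho\,\delta(v-u)\,d\mu$ solve the Vlasov equations. Every bounded initial distribution with bounded velocity support has this form: take $\alpha=(s,v)$, $u=v$, and $\rho=f_s(x,v)$. No regularity in $v$ is required. For $d=1$, Eq.\,\eqref{VP} is the usual VP system on the line when field and current vanish at infinity. For periodic data it is the Vlasov-Amp\`ere system, which agrees with periodic VP for data symmetric under $(x,v)\mapsto(-x,-v)$.
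\end{remark}

The limit system is built from nonlinear traveling waves without trapped particles\cite{BGK}. For a function of the phase $\theta\in\mathbb{T}$, write $\av{g}$ for its mean, $\widetilde g=g-\av{g}$, and $g'=\partial_\theta g$. Wave vectors are written $k=\kappa\nu$ with $|\nu|=1$, and $\perp$ denotes the component orthogonal to $\nu$. If $d=1$ then $\nu=1$, and $\kappa=k$ may vanish or change sign.

\begin{definition}\label{def:wave}
A Langmuir wave with mean densities $n$, mean velocities $p$, wave vector $k$, and frequency $\omega>0$ is a periodic profile $U=(\rho,u,\psi)(\theta)$, with $\psi$ independent of $\alpha$, such that $D=\omega-k\cdot u>0$, $\av{U}=(n,p,0)$, and
\begin{equation}\label{wave}
\mathcal{N}(U):=\big((D\rho)',\;\; Du'+b\nu\psi',\;\; \omega\psi''-\nu\cdot\widetilde j\,\big)=0.
\end{equation}
Its field is $e=\nu\psi'$, and its velocity has the form $u=p+\nu w$. Set
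\begin{gather*}
K=\tfrac12\av{|u|^2},\qquad V=\frac{\av{u/D}}{\av{1/D}},\qquad r=\frac{n\,\nu\cdot(u-V)}{D},\\
A=\mm{\av{rw}},\qquad G=\mm{\av{rw\,(p+\tfrac12\nu w)}},\qquad H=\tfrac12\mm{\av{\rho|u|^2}}+\tfrac12\av{\psi'^2}.
\end{gather*}
The last three quantities are the wave action, the action flux, and the energy density.
\end{definition}

The first component of Eq.\,\eqref{wave} gives $\rho=n/(D\av{1/D})$. Since $1/\av{1/D}=\omega-k\cdot V$, it follows that
\begin{equation}\label{rid}
\av{r}=0,\qquad \rho=n+\kappa r,\qquad \rho u=nV+r\,(\omega\nu+\kappa p_\perp),\qquad \av{rw}\,k=n(V-p).
\end{equation}
The other two components then become
\begin{equation}\label{bern}
(\omega-k\cdot p)\,w-\tfrac12\kappa\,(w^2-\av{w^2})+b\psi=0,\qquad \psi''=\mm{br}.
\end{equation}

The following Lemma constructs the waves, along with their response to a forcing $R$. Fix an integer $\ell\geq1$. Profiles lie in $C^{\ell+1}\times C^{\ell+1}\times C^{\ell+2}$ and forcings $R=(R_1,R_2,R_3)$ lie in $C^\ell$, with $\av{\psi}=\av{R_3}=0$. The \emph{amplitude} of a profile is $a=2\av{\psi\,(\cos\theta,\sin\theta)}\in\mathbb{R}^2$. A triple $\gamma=(\gamma_1,\gamma_2,\gamma_3)$, with $\gamma_1,\gamma_2$ independent of $\theta$ and $\gamma_3\in\mathbb{R}^2$, is identified with the forcing $(\gamma_1,\gamma_2,\gamma_3\cdot(\cos\theta,\sin\theta))$. The plasma frequency is $\omega_p=\mm{b^2n}^{1/2}$.

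\begin{lemma}\label{lem:wave}
Let $M>0$ and write $z=(n,p,a,\kappa,\nu)$. On a complex neighborhood of uniform width of the real set
\[
|n|,|p|,|a|\leq M,\qquad \omega_p^2\geq 1/M,\qquad |\nu|=1,\qquad \kappa=0,\qquad R=0,
\]
there are bounded holomorphic maps $\omega=\Omega(z)$, $U=\mathcal{U}(z,R)$, and $\Gamma(z,R)$, real for real arguments, with the following properties. The value of $\Gamma$ is a linear map from forcings to triples $\gamma$. The profile $U$ has mean $(n,p,0)$ and amplitude $a$, and
\begin{equation}\label{forced}
\mathcal{N}(U)=R+\Gamma(z,R)R .
\end{equation}
In particular $\mathcal{U}(z,0)$ is a Langmuir wave. Rotating $a$ shifts its phase, and its $\omega,K,V,G,H$ are analytic functions of $(n,p,A,\kappa,\nu)$. At $\kappa=0$,
\begin{equation}\label{k0}
\omega=\omega_p,\qquad \psi=a_1\cos\theta+a_2\sin\theta,\qquad \rho=n,\qquad u=p-\frac{b\nu\psi}{\omega_p},\qquad V=p,\qquad A=\frac{|a|^2}{2\omega_p}.
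\end{equation}
\end{lemma}

\begin{proof}
First treat $\omega$ as a parameter and solve $\mathcal{N}(U)=R+\gamma$ for $(U,\gamma)$, with the mean and amplitude of $U$ prescribed. At $\kappa=0$, $R=0$, $\omega=\omega_p$, Eq.\,\eqref{k0} is a solution with $\gamma=0$. The linearized equations there are
\begin{equation}\label{lin}
\omega\dot\rho'=R_1+\gamma_1,\qquad \omega\dot u'+b\nu\dot\psi'=R_2+\gamma_2,\qquad
\omega\dot\psi''-\nu\cdot\mm{b(u\dot\rho+n\dot u)}^{\sim}=R_3+\gamma_3\cdot(\cos\theta,\sin\theta),
\end{equation}
where $\dot U$ has zero mean and zero amplitude. The first equation determines $\gamma_1$ and $\dot\rho$. The second determines $\gamma_2$ and $\dot u+b\nu\dot\psi/\omega$. The third then prescribes $\omega(\dot\psi''+\dot\psi)-\gamma_3\cdot(\cos\theta,\sin\theta)$, which determines $\gamma_3$ and $\dot\psi$. The inverse is uniformly bounded and $\mathcal{N}$ is polynomial. The implicit function theorem therefore gives a locally unique holomorphic solution on a neighborhood of uniform width.

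Let $R=0$. Averaging the first equation gives $\gamma_1=0$. Averaging the $\nu$-component of the second gives $\nu\cdot\gamma_2=0$, because $D\,\nu\cdot u'$ is a derivative. The remaining components read $u_\perp'=\gamma_2/D$, so $\gamma_2=0$. By uniqueness, the map $a\mapsto\gamma_3$ commutes with the action of $O(2)$ induced by shifts and reflections of $\theta$. On the axis $a_2=0$ it is thus an odd function of $a_1$, directed along that axis. Hence $\gamma_3=\chi a$, with $\chi$ holomorphic in $(n,p,a_1^2+a_2^2,\kappa,\nu,\omega)$. At $\kappa=0$ one has $\chi=\omega_p^2/\omega-\omega$, so $\chi=0$ can be solved for $\omega=\Omega(z)$.

With this choice $\gamma(z,0)=0$, and $\Gamma=\int_0^1\partial_R\gamma(z,\tau R)\,d\tau$ gives Eq.\,\eqref{forced}. The averaged quantities are $O(2)$-invariant, hence holomorphic in $a_1^2+a_2^2$. By Eq.\,\eqref{k0}, $A$ can replace this variable once the neighborhood is reduced.
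\end{proof}

From now on all waves belong to this family. The bound $M$ is arbitrary, and the allowed range of $\kappa$ does not depend on $\ep$.

\begin{definition}\label{def:limit}
The modulated quasineutral Vlasov-Poisson (MQNVP) system for $(n,p,k,A)$ and the mean electric field $E=QE$ is
\begin{align}
&\partial_tn+\nabla\cdot(nV)=0,\label{Mn}\\
&\partial_tp+\nabla K+\Xi V=bE,\qquad \Xi_{ij}=\partial_jp_i-\partial_ip_j-bB_{ij},\label{Mp}\\
&\partial_tk+\nabla\omega=0,\label{Mk}\\
&\partial_tA+\nabla\cdot G=0,\label{MA}\\
&\mm{bn}+\sigma_0=0,\qquad Q\mm{bnV}=0.\label{Mc}
\end{align}
Here $k$ is curl-free, and nowhere zero if $d\geq2$. The functions $\omega,K,V,G$ of $(n,p,k,A)$ are those of Lemma \ref{lem:wave}.
\end{definition}

\begin{remark}
If $A=0$ then $K=|p|^2/2$ and $V=p$, and Eqs.\,\eqref{Mn}, \eqref{Mp}, \eqref{Mc} are the standard quasineutral model. For one species, constant $\sigma_0$, and $d=2$, that model is the QNVP system of Ref.\,\onlinecite{BKMTT}, up to scaling. If $A\neq0$, the system retains the full dependence of the wave on its amplitude and on the ratio of Debye length to wavelength.
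\end{remark}

\section{Hamiltonian formulation\label{sec:ham}}

This Section shows that wave action is the momentum conjugate to the phase of the oscillation. Write $k=\nabla S$ and $\omega=-\partial_tS$, and introduce the oscillation-center distributions $F_s(t,x,\cdot)=\int_{b=b_s}n\,\delta(\cdot-p)\,d\mu$.

\begin{proposition}\label{prop:ham}
Along any smooth family of Langmuir waves,
\begin{equation}\label{first}
\delta H=\mm{K\,\delta n+nV\cdot\delta p}+\omega\,\delta A+G\cdot\delta k .
\end{equation}
On a solution of MQNVP, $K$ and $V$ are the values on the streams of functions $K_s(t,x,p)$ and $\partial_pK_s$, and
\begin{equation}\label{kin}
\partial_tF_s+\partial_pK_s\cdot\partial_xF_s+\big(b_sE+b_sB\,\partial_pK_s-\partial_xK_s\big)\cdot\partial_pF_s=0 .
\end{equation}
Equations \eqref{kin}, \eqref{Mk}, and \eqref{MA} are Hamilton's equations for $\int\big(H+P\,(\mm{bn}+\sigma_0)\big)\,dx$, where the potential $P$ of $E=-\nabla P$ is the multiplier for neutrality. The Poisson bracket is
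\[
\{\mathcal{F},\mathcal{G}\}=\sum_s\int F_s\Big\{\frac{\delta\mathcal{F}}{\delta F_s},\frac{\delta\mathcal{G}}{\delta F_s}\Big\}_s\,dx\,dp
+\int\Big(\frac{\delta\mathcal{F}}{\delta A}\frac{\delta\mathcal{G}}{\delta S}-\frac{\delta\mathcal{F}}{\delta S}\frac{\delta\mathcal{G}}{\delta A}\Big)\,dx,
\]
with $\{g,h\}_s=\partial_xg\cdot\partial_ph-\partial_pg\cdot\partial_xh+b_s\,\partial_pg\cdot B\,\partial_ph$. On the line, variations are taken with compact support.
\end{proposition}

\begin{proof}
Vary the first equation in \eqref{bern}, multiply by $r$, and average. Terms independent of $\theta$ drop out. Since $\av{rD\,\delta w}=n\av{w\,\delta w}=n(\delta K-p\cdot\delta p)$ and $\delta\kappa=\nu\cdot\delta k$, Eq.\,\eqref{rid} gives
\begin{equation}\label{single}
n\,\delta K-nV\cdot\delta p+\av{rw}\,\delta\omega-\av{rw(p+\tfrac12\nu w)}\cdot\delta k+b\av{r\,\delta\psi}=0 .
\end{equation}
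Integrating over labels and using $\psi''=\mm{br}$ yields
\begin{equation}\label{lag}
\mm{n\,\delta K}+A\,\delta\omega-\tfrac12\delta\av{\psi'^2}=\mm{nV\cdot\delta p}+G\cdot\delta k .
\end{equation}
Next, $\av{r}=0$ and Eq.\,\eqref{bern} imply
\begin{equation}\label{ru2}
\tfrac12\av{r|u|^2}=\av{rw(\nu\cdot p+\tfrac12w)},\qquad \tfrac12\kappa\av{r|u|^2}=\av{r(\omega w+b\psi)} .
\end{equation}
With $\rho=n+\kappa r$, this shows that $H=\mm{nK}+\omega A-\frac12\av{\psi'^2}$. Varying this expression and using Eq.\,\eqref{lag} proves Eq.\,\eqref{first}.

Now fix $(\omega,k,\psi)$. The first equation in \eqref{bern} has at most one mean-zero solution $w$ with $D>0$. This is clear if $\kappa=0$. Otherwise it follows because $D^2-2b\kappa\psi$ is constant and $\av{D}=\omega-k\cdot p$. The solution persists under small changes of the parameters, since $\delta w\mapsto(D\,\delta w)^\sim$ is invertible on mean-zero functions. This defines $K_s$ near the streams, and Eq.\,\eqref{single} with $n=1$ gives $\partial_pK_s=V$.

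By the chain rule, Eq.\,\eqref{Mp} becomes $\partial_tp+V\cdot\nabla p=b(E+BV)-\partial_xK_s$. Together with Eq.\,\eqref{Mn} this gives Eq.\,\eqref{kin}. Finally, Eq.\,\eqref{first} says that the derivatives of $\int H\,dx$ with respect to $F_s$, $A$, and $S$ are $K_s$, $\omega$, and $-\nabla\cdot G$, which yields Hamilton's equations. The bracket is the sum of the Vlasov Lie-Poisson bracket and a canonical bracket in independent variables, so it satisfies the Jacobi identity.
\end{proof}

\section{The quasineutral limit\label{sec:limit}}

This Section proves that MQNVP is the limit of VP, in the following strong sense.

\begin{definition}\label{def:follow}
A family $(\rho^\ep,u^\ep,e^\ep)$ of solutions of Eq.\,\eqref{VP} follows a solution of MQNVP on $[0,T]$ if there are profiles $\Phi^\ep(t,x,\theta)$, phases $S^\ep(t,x)$, and constants $c,C>0$ such that
\begin{gather}
\sup_{t\in[0,T],\,x}\big|(\rho^\ep,u^\ep,e^\ep)(t,x)-\Phi^\ep\big(t,x,S^\ep(t,x)/\ep\big)\big|\leq C\exp(-c/\ep),\label{expo}\\
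\Phi^\ep=(\rho,u,\nu\psi')+O(\ep),\qquad (\partial_tS^\ep,\nabla S^\ep)=(-\omega,k)+O(\ep).\label{lead}
\end{gather}
Here $(\rho,u,\psi)(t,x,\cdot)$ is a Langmuir wave with parameters $(n,p,k,A)(t,x)$, and does not depend on $\ep$. The functions in Eq.\,\eqref{lead} are holomorphic, with uniform errors, on a fixed complex neighborhood of $[0,T]\times\XX$.
\end{definition}

The first result concerns general data. They need only satisfy Gauss's law, with an electric energy density of order one.

\begin{theorem}\label{thm:slab}
Let $d=1$. Let $\rho^0\geq0$, $\rho^1$, $u^0$, $e^0$ be analytic, with
\[
\mm{b\rho^0}+\sigma_0=0,\qquad \mm{b\rho^1}=\partial_xe^0,\qquad \inf_x\mm{b^2\rho^0}>0 .
\]
Set $\omega_p^2=\mm{b^2\rho^0}$ and $j^0=\mm{b\rho^0u^0}$. There is $T>0$ such that MQNVP has a unique analytic solution on $[0,T]$ with initial data
\begin{equation}\label{data}
n=\rho^0,\qquad p=u^0-\frac{b\,j^0}{\omega_p^2},\qquad k=0,\qquad A=\frac{\mathcal{E}}{\omega_p},\qquad\text{where }\ \mathcal{E}=\frac12\Big((e^0)^2+\frac{(j^0)^2}{\omega_p^2}\Big).
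\end{equation}
For all small $\ep$, the classical solution of Eq.\,\eqref{VP} with initial data $(\rho^0+\ep\rho^1,u^0,e^0)$ exists on $[0,T]$, and these solutions follow that solution of MQNVP.
\end{theorem}

The second result holds in higher dimensions and includes the magnetic field.

\begin{theorem}\label{thm:train}
Let $d\geq2$ and $\mm{b^2}>0$. Let $n^0$, $V^0$, $a^0$ be analytic, with
\[
\inf_{x,\alpha}n^0>0,\qquad \mm{bn^0}+\sigma_0=0,\qquad \nabla\cdot\mm{bn^0V^0}=0 .
\]
Let $\Theta:\mathbb{T}^d\to\mathbb{T}$ be analytic, without critical points. There is $\lambda_0>0$ such that the following holds for each fixed $\lambda\in(0,\lambda_0]$. At every $x$ there is a Langmuir wave with $n=n^0$, $V=V^0$, $a=a^0$, and $k=\lambda\nabla\Theta$. With these initial data MQNVP has a unique analytic solution on an interval $[0,T]$. This solution is followed on $[0,T]$ by classical solutions of Eq.\,\eqref{VP} with positive densities, defined for $\ep=\lambda/N$ and all large integers $N$, and with initial phase $S^\ep/\ep=N\Theta$.
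\end{theorem}

The restriction $\ep=\lambda/N$ only serves to fit the wave on the torus. The theorems have the following consequences.

\begin{corollary}\label{cor:fail}
In both theorems $\rho^\ep$, $u^\ep$, and $\rho^\ep u^\ep$ converge weakly on $(0,T)\times\XX$ to $n$, $p$, and $nV$, and $f_s^\ep$ converges weakly to $\overline f_s=\int_{b=b_s}\av{\rho\,\delta(v-u)}\,d\mu$. Suppose that in Theorem \ref{thm:slab} all charges are mobile, $\sigma_0=0$, and $\mathcal{E}$ is not constant. Then neither the weak limits $\overline f_s$ nor the filtered distributions $F_s$ solve the standard quasineutral model
\begin{equation}\label{standard}
\partial_tf_s+v\,\partial_xf_s+b_sE\,\partial_vf_s=0,\qquad \sum_sb_s\int f_s\,dv=0,
\end{equation}
for any locally integrable $E$, on any open subinterval of $[0,T]$.
\end{corollary}

The proof first constructs a formal two-scale solution whose coefficients grow no faster than $C^ii!$. Truncating it leaves a residual of size $\exp(-c/\ep)$. The VP flow amplifies errors by at most $\exp(Ct/\ep)$, so the approximation remains valid for a time independent of $\ep$.

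\subsection{An algebra of formal series}

Let $|\cdot|$ denote the H\"older norm of $C^{1/2}(\XX)$, for functions with values in a Banach space. For $0<\eta\leq1$, let $\mathbb{A}_\eta$ be the Banach space of formal series in $\ep$ and $t$,
\[
X=\sum_{i,l\geq0}\ep^i\,\frac{t^l}{l!}\,X_{il}(x),\qquad 
\|X\|=\sum_{i,l,\beta}\frac{\eta^{3i+2l+|\beta|}}{(i+l+|\beta|)!}\,|\partial_x^\beta X_{il}|<\infty .
\]
The weights are chosen so that a derivative can be paid for either by a factor of $\ep$ or by a time integration $\partial_t^{-1}=\int_0^t$.

\begin{lemma}\label{lem:alg}
The following statements hold. In (a)--(d) the constants are independent of small $\eta$.
\begin{enumerate}
\item[(a)] Bounded bilinear maps between the target spaces extend to $\mathbb{A}_\eta$ with the same bound.
\item[(b)] The operators $\ep$, $\partial_t^{-1}$, $\ep\partial_t$, $\ep\partial_{x_j}$, and $\partial_t^{-1}\partial_{x_j}$ have norm at most $\eta$. Restriction to $t=0$ and the projection $Q$ are bounded.
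\item[(c)] If $\Lambda(x,y)$ is bounded and holomorphic for $|\mathrm{Im}\,x|<R_0$ and $|y|<R_0$, then $X\mapsto\Lambda(x,X)$ is bounded and Lipschitz on $\|X\|\leq R_0/6$.
\item[(d)] Let $L$ be built from $Q$ and multiplication by analytic operator-valued functions of $x$. Suppose $L$ is an isomorphism between $C^{1/2}$ spaces, some of whose components may be restricted to the range of $Q$. Then $L^{-1}$ is bounded on $\mathbb{A}_\eta$.
\item[(e)] Each $X\in\mathbb{A}_\eta$ has the form $\sum_i\ep^iX_i(t,x)$, where the $X_i$ are holomorphic on a common set $|t|,|\mathrm{Im}\,x|<T_0$ and are bounded there by $C_0^{i+1}i!$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from Leibniz's rule and the inequality $\binom{l}{l'}\binom{\beta}{\beta'}\leq\binom{i+l+|\beta|}{i'+l'+|\beta'|}$. Each of the five operators in (b) raises $3i+2l+|\beta|$ by at least one and does not lower $i+l+|\beta|$. The projection $Q$ is bounded on $C^{1/2}$ and commutes with derivatives.

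For (c), Cauchy's estimates bound the norm of a function of $x$ alone by a constant times its supremum on the strip. The $q$-linear Taylor coefficient of $\Lambda$ at $y=0$ therefore has norm at most $C(3/R_0)^q$ in $\mathbb{A}_\eta$. Now apply (a) and sum over $q$.

For (d), solve $LX_{il}=Y_{il}$ for each $(i,l)$. The translate of $X_{il}$ by $h$ solves an equation whose operator and right side depend smoothly on $h$, so $X_{il}$ is smooth. Differentiate the equation and sum over $i+l+|\beta|\leq q$. As in (a), the terms with a derivative on a coefficient contribute at most $C\eta$ times the corresponding partial sum for $\|X\|$. Absorb them and let $q\to\infty$.

Part (e) follows by summing Taylor series in $t$ and $x$, since $|\partial_x^\beta X_{il}|\leq\|X\|\,(3d/\eta^3)^{i+l+|\beta|}\,i!\,l!\,\beta!$.
\end{proof}

\subsection{The two-scale solution}

Suppose that $\partial_tk+\nabla\omega=0$ and that $k$ is curl-free. On functions of $(t,x,\theta)$ evaluated at $\theta=S/\ep$, the derivatives $\ep\partial_t$ and $\ep\nabla$ act as the commuting operators
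\[
\DD_t=\ep\partial_t-\omega\partial_\theta,\qquad \DD=\ep\nabla+k\partial_\theta .
\]
Write the field as $e=\nu\psi'+\ep(E+g)$, where $E=QE$ is independent of $\theta$. Here $g=0$ if $d=1$, and $g=\nabla(\psi/\kappa)$ if $d\geq2$. In the second case $e=-\DD\varphi$, with $\varphi=P-\psi/\kappa$ and $E=-\nabla P$. In terms of the total current $J=j+\DD_te$, the two-scale form of VP is
\begin{gather}
\DD_t\rho+\DD\cdot(\rho u)=0,\qquad \DD_tu+u\cdot\DD u=b(e+\ep Bu),\label{two1}\\
J=0\quad(d=1),\qquad \DD\cdot J=0\quad(d\geq2),\label{two2}\\
\DD\cdot e=\sigma .\label{two3}
\end{gather}
At $t=0$ impose, for $d=1$,
\begin{equation}\label{ic1}
k=0,\qquad (\rho,u,\psi')|_{\theta=0}=(\rho^0+\ep\rho^1,\,u^0,\,e^0-\ep E),\qquad \av{j}=-\ep^2\partial_tE .
\end{equation}
For $d\geq2$ impose instead, with $\omega_p^2=\mm{b^2n^0}$,
\begin{equation}\label{ic2}
k=\lambda\nabla\Theta,\qquad a=a^0,\qquad \av{\rho}=n^0\Big(1+\frac{\ep^2b\,\nabla\cdot E}{\omega_p^2}\Big),\qquad \av{\rho u}=n^0\Big(V^0-\frac{\ep^2b\,\partial_tE}{\omega_p^2}\Big).
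\end{equation}
Note that $\av{J}=\av{j}+\ep^2\partial_tE$. In both cases the initial conditions thus give $Q\av{J}=0$ at $t=0$.

\begin{proposition}\label{prop:formal}
Under the hypotheses of either theorem, and for small $\eta$, Eqs.\,\eqref{two1}--\eqref{two3} with these initial conditions have a real solution with $\rho,u,\psi,e,E,\omega,k\in\mathbb{A}_\eta$, and with $\varphi\in\mathbb{A}_\eta$ if $d\geq2$. Its term of order $\ep^0$ is a Langmuir wave at each $(t,x)$ with $t$ small.
\end{proposition}

\begin{proof}
The proof (A) reformulates the equations, (B) shows that they are a small perturbation of a linear system, (C) inverts that system, and (D) recovers Gauss's law.

(A) One has $J=j-\omega\nu\psi''+\ep J_1$, where $J_1=\partial_t(\nu\psi')-\omega g'+\ep\partial_t(E+g)$. Equations \eqref{two1} and the oscillating part of Eq.\,\eqref{two2} are therefore equivalent to $\mathcal{N}(U)=\ep\mathcal{W}$, where
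\begin{equation}\label{W}
\mathcal{W}_1=\partial_t\rho+\nabla\cdot(\rho u),\qquad
\mathcal{W}_2=\partial_tu+u\cdot\nabla u-b(E+g+Bu),\qquad
\mathcal{W}_3=\nu\cdot\widetilde J_1+\kappa^{-1}\partial_\theta^{-1}\nabla\cdot\widetilde J .
\end{equation}
Here $\partial_\theta^{-1}$ is the mean-zero primitive, and the last term is omitted if $d=1$. The mean part of Eq.\,\eqref{two2} is $Q\av{J}=0$, and it suffices to impose its time derivative.

Regard $(\kappa,\nu)$ as functions of $k$, which are holomorphic near the initial values, and write $z=(n,p,a,k)$. Seek $U=\mathcal{U}(z,\ep W)$ and $\omega=\Omega(z)$. At $\ep=0$ the initial conditions determine an analytic function $z^0(x)$, as follows.

If $d=1$, Eq.\,\eqref{k0} shows that $(\rho,u,\psi')|_{\theta=0}$ and $\av{j}$ equal $(n,\,p-ba_1/\omega_p,\,a_2)$ and $\mm{bnp}$. This map of $(n,p,a)$ has an explicit holomorphic inverse. It gives $a=(-j^0/\omega_p,e^0)$ and the data \eqref{data}. If $d\geq2$, recall that $V=p$ at $\kappa=0$. For small $\lambda$ the equation $V=V^0$ therefore has an analytic solution $p^0$, which tends to $V^0$ on a strip as $\lambda\to0$. Moreover $\partial_p\av{\rho u}=n^0\partial_pV$ is invertible. In both cases $M$ is chosen larger than the bounds on these data.

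The implicit function theorem now rewrites the full initial conditions as $z|_{t=0}=\mathcal{Z}(x,\ep y)$, where
\[
y=(1,\;W,\;E,\;\ep\partial_tE,\;\ep\nabla\cdot E)|_{t=0},
\]
$\mathcal{Z}$ is bounded and holomorphic, and $\mathcal{Z}(x,0)=z^0(x)$. Thus $z|_{t=0}=z^0+\ep\zeta$, where $\zeta=\mathcal{Z}_1(x,\ep y)\,y$ and $\mathcal{Z}_1$ is also bounded and holomorphic.

Take $X=(Z,W,E)\in\mathbb{A}_\eta$ as the unknown, and set $z=z^0+\ep\zeta+\partial_t^{-1}Z$. The initial conditions then hold for every $X$. By Eq.\,\eqref{forced}, Eqs.\,\eqref{two1}--\eqref{two2} follow from
\begin{equation}\label{system}
W-\mathcal{W}=0,\qquad \Gamma(z,\ep W)W=0,\qquad Z_k+\nabla\omega=0,\qquad Q\partial_t\av{j}+(\ep\partial_t)^2E=0 .
\end{equation}
The third equation also keeps $k$ curl-free.

(B) Call a function of $X$ \emph{tame} if, on each fixed ball of $\mathbb{A}_\eta$, it is defined, bounded, and Lipschitz, uniformly for sufficiently small $\eta$. Write $Y_1\approx Y_2$ if $(Y_1-Y_2)/\eta$ is tame. By Lemma \ref{lem:alg}, products of tame functions are tame, and each of the five small operators sends a tame function to one that is $\approx0$. In particular $\zeta$ is tame, and
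\[
z\approx z^0,\qquad \nabla z=\nabla z^0+\ep\nabla\zeta+\partial_t^{-1}\nabla Z\approx\nabla z^0,\qquad \partial_tz=Z .
\]
Let $\Lambda(z,R)$ be bounded and holomorphic on a uniform neighborhood of the values of $(z^0,0)$. Write $\Lambda(z,\ep W)=\Lambda(z,0)+\ep\,\Lambda_1(z,\ep W)W$. The factor $\ep$ in the second term absorbs one derivative. Hence
\begin{equation}\label{rule}
\Lambda(z,\ep W)\approx\Lambda(z^0,0),\qquad \nabla[\Lambda(z,\ep W)]\approx\nabla[\Lambda(z^0,0)],\qquad \partial_t[\Lambda(z,\ep W)]\approx\partial_z\Lambda(z^0,0)Z .
\end{equation}
These rules apply to $\rho$, $u$, $\rho u$, $\omega$, $\Gamma$, $\nu\psi'$, and $j-\omega\nu\psi''$, and also to $\nu$, $\kappa^{-1}$, and $\psi/\kappa$ if $d\geq2$. They show that $g$ and $J_1$ are tame. The only other differentiated terms in Eq.\,\eqref{system} are $\ep\partial_t(E+g)$, $\ep\nabla\cdot\widetilde J_1$, and $(\ep\partial_t)^2E$, and all three are $\approx0$.

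The left side of Eq.\,\eqref{system} is consequently $\approx LX-Y^0$, where $Y^0(x)$ is a fixed analytic function and
\[
LX=\big(W-\mathcal{T}Z+(0,bE,0),\;\;\Gamma W,\;\;Z_k,\;\;Q\,\partial_z\av{j}\,Z\big),\qquad \mathcal{T}=\partial_z(\rho,u,\psi').
\]
All coefficients are evaluated at $(z^0(x),0)$. The identity $\nu\cdot\partial_t(\nu\psi')=\partial_t\psi'$ was used here.

(C) The first and third components of $L$ eliminate $W$ and $Z_k$. It remains to invert
\[
L'(Z_n,Z_p,Z_a,E)=\big(\Gamma[\mathcal{T}Z-(0,bE,0)],\;\;Q\,\partial_z\av{j}\,Z\big),\qquad Z_k=0 .
\]
The coefficients of $L'$ are holomorphic in $(n,p,a,\kappa,\nu)$, including at $\kappa=0$. There $\Gamma$ is the map $R\mapsto\gamma$ defined by Eq.\,\eqref{lin}. Let $\partial_Z$ denote the derivative of Eq.\,\eqref{k0} along $Z$. The forcing is
\[
R=\big(Z_n,\;\;Z_p-bE-b\nu\,\partial_Z(\psi/\omega_p),\;\;\partial_Z\psi'\big).
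\]
Equation \eqref{lin} is solved by $\dot\rho=0$, $\dot\psi=0$, and $\dot u=b\nu\,\omega_p^{-1}\partial_Z(\psi'/\omega_p)$, with $\gamma_3\cdot(\cos\theta,\sin\theta)=-\partial_Z\psi'-\omega_p\partial_Z(\psi'/\omega_p)$. Thus at $\kappa=0$
\[
L'(Z_n,Z_p,Z_a,E)=\Big(-Z_n,\;\;bE-Z_p,\;\;\mathsf{J}\Big[\frac{\mm{b^2Z_n}}{2\omega_p^2}\,a-2Z_a\Big],\;\;Q\mm{b(pZ_n+nZ_p)}\Big),
\]
where $\mathsf{J}(a_1,a_2)=(a_2,-a_1)$. Eliminating $Z$ leaves the operator $E\mapsto Q(\omega_p^2E)$ on the range of $Q$.

If $d=1$, this operator is multiplication by a function bounded below. Since $\kappa=0$ initially, $L$ is invertible. If $d\geq2$, inverting it means solving $\nabla\cdot(\omega_p^2\nabla P)=\nabla\cdot Y$. It is an isomorphism of $C^{1/2}$ gradient fields by the Lax-Milgram lemma and Schauder estimates. As $\lambda\to0$, the direction $\nu$ stays fixed and $L'$ converges in operator norm to its value at $\kappa=0$, $p=V^0$. So $L$ is invertible for $\lambda\leq\lambda_0$.

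By Lemma \ref{lem:alg}(d), Eq.\,\eqref{system} now has the form $X=L^{-1}Y^0+\eta\,\Psi(X)$ with $\Psi$ tame. For small $\eta$ this is a contraction on a fixed ball, and its fixed point is real. The term of order $\ep^0$ in $U$ is $\mathcal{U}(z|_{\ep=0},0)$, which is a Langmuir wave.

(D) Let $\mathcal{R}=\DD\cdot e-\sigma$. Equations \eqref{two1}--\eqref{two2} give $\DD_t\mathcal{R}=0$. Hence $\av{\mathcal{R}}$ is constant in time and $\omega\widetilde{\mathcal{R}}'=\ep\partial_t\widetilde{\mathcal{R}}$. Induction on the order in $\ep$ gives $\widetilde{\mathcal{R}}=0$. At $t=0$, Eq.\,\eqref{ic1} gives $\mathcal{R}|_{\theta=0}=0$, while Eq.\,\eqref{ic2} gives $\av{\mathcal{R}}=0$. In both cases $\mathcal{R}=0$.
\end{proof}

\subsection{Exact solutions}

Pass to the fast variables $\tau=t/\ep$ and $x/\ep$, in which Eq.\,\eqref{VP} reads
\begin{equation}\label{fast}
\partial_\tau\rho+\nabla\cdot(\rho u)=0,\qquad \partial_\tau u+u\cdot\nabla u=b(e+\ep Bu),\qquad \partial_\tau e+Qj=0,\qquad \nabla\cdot e=\sigma .
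\end{equation}
Fix an integer $m>d/2+2$. Let $\|\cdot\|_m$ be the norm of $W^{m,\infty}(\mathbb{R})$ if $d=1$, and the norm of $H^m$ on the dilated torus if $d\geq2$. Measure states by $\|\rho\|_m+\|u\|_{m+1}+\|e\|_{m+1}$. Classical solutions are understood to be locally bounded in this norm.

\begin{proposition}\label{prop:shadow}
Suppose that $(\rho^a,u^a,e^a)$, with $e^a=Qe^a$, has spatial derivatives through order $m+2$ bounded uniformly in $\ep$ for $0\leq\tau\leq T_1/\ep$. Suppose it solves Eq.\,\eqref{fast} with residuals that are $O(\exp(-c_0/\ep))$ in $\|\cdot\|_{m+1}$. Consider initial data that satisfy $\nabla\cdot e=\sigma$ and $e=Qe$, and lie within $O(\exp(-c_0/\ep))$ of its initial value. Then there is $T>0$ such that, for small $\ep$, Eq.\,\eqref{fast} has a unique classical solution on $[0,T/\ep]$. It stays within $O(\exp(-c_0/2\ep))$ of $(\rho^a,u^a,e^a)$.
\end{proposition}

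\begin{proof}
Fields with $e=Qe$ satisfy
\begin{equation}\label{ell}
\|e\|_{m+1}\leq C(\|e\|_0+\|\nabla\cdot e\|_m),
\end{equation}
and $\|Qj\|_0\leq\|j\|_0$. The constants here and in the Sobolev product estimates do not depend on the size of the torus.

Local existence follows by iteration. Given $e$, solve the second equation of \eqref{fast} for $u$, solve the first for $\rho$, and take $e(0)-\int_0^\tau Qj$ as the new field. The new field satisfies Gauss's law, so Eq.\,\eqref{ell} bounds it in $\|\cdot\|_{m+1}$. On a short interval, transport estimates show that this map preserves a ball in $\|\cdot\|_{m+1}$ and contracts in $\|\cdot\|_m$. The solution is unique and continues as long as its norm stays bounded.

Let hats denote the difference between the exact and approximate solutions. Let $\mathcal{D}(\tau)$ be the norm of this difference, and put $\epsilon_0=\exp(-c_0/\ep)$. Up to residuals,
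\[
\partial_\tau\hat\rho+\nabla\cdot(\hat\rho u)=-\nabla\cdot(\rho^a\hat u),\qquad
\partial_\tau\hat u+u\cdot\nabla\hat u=-\hat u\cdot\nabla u^a+b(\hat e+\ep B\hat u),\qquad \partial_\tau\hat e=-Q\hat\jmath .
\]
As long as $\mathcal{D}\leq1$, the transport and commutator estimates give
\[
\|\hat\rho\|_m+\|\hat u\|_{m+1}+\|\hat e\|_0\leq C\epsilon_0+C\int_0^\tau(\mathcal{D}+\epsilon_0)\,d\tau' .
\]
Up to a residual, $\nabla\cdot\hat e=\mm{b\hat\rho}$. By Eq.\,\eqref{ell}, the same bound therefore holds for $\mathcal{D}$. Gronwall's inequality gives $\mathcal{D}\leq C\epsilon_0\exp(C\tau)$. The choice $T=\min(T_1,c_0/2C)$ closes the continuity argument.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:slab} and \ref{thm:train}]
It remains (A) to construct the exact solutions, (B) to show that the leading term solves MQNVP, and (C) to prove uniqueness for MQNVP.

(A) Apply Proposition \ref{prop:formal} with $\ell=m+4$. Set $S=S^0-\partial_t^{-1}\omega$, where $S^0=0$ if $d=1$ and $S^0=\lambda\Theta$ if $d\geq2$. Let $C_0$ be a constant in Lemma \ref{lem:alg}(e) for all the series involved. Truncate $\rho$, $u$, $e$, and $S$ after order $I=\lfloor1/(2C_0\ep)\rfloor$. If $d\geq2$, truncate $\varphi$ in place of $e$ and set $e=-\DD\varphi$. This defines $\Phi^\ep$ and $S^\ep$.

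For $i\leq I$ the term of order $i$ is bounded by $C_0(C_0\ep)^ii!$. This is at most $C_02^{-i}$, and at most $C\ep\,i\,2^{-i}$ if $i\geq1$. By Cauchy's estimates, derivatives in $(t,x)$ obey similar bounds on a smaller domain. This proves Eq.\,\eqref{lead}.

Equations \eqref{two1}--\eqref{two3} are polynomial in $\ep$, the truncated series, and their derivatives. The terms of total order at most $I$ cancel. The others sum to at most $C\sum_{i>I}i^q2^{-i}$ for a fixed $q$, which is exponentially small. Now set $\theta=S^\ep/\ep$. If $d\geq2$ the result is periodic because $S^0/\ep=N\Theta$, and its field is exactly a gradient. Derivatives in the fast variables act as $\DD_t$ and $\DD$, so they are uniformly bounded. Passing to $H^{m+1}$ on the dilated torus, and from $\nabla\cdot J$ to $QJ$, costs only powers of $\ep$. The approximate solution thus satisfies the hypotheses of Proposition \ref{prop:shadow}.

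If $d=1$, Eq.\,\eqref{ic1} shows that its initial value is exactly $(\rho^0+\ep\rho^1,u^0,e^0)$. If $d\geq2$, add $b/\mm{b^2}$ times the Gauss residual to its initial density. The corrected data satisfy Gauss's law exactly, and their density is positive for small $\ep$. Proposition \ref{prop:shadow} then gives Eq.\,\eqref{expo}.

(B) In this part all quantities denote terms of order $\ep^0$, except inside exact two-scale identities. Equation \eqref{Mk} is part of Eq.\,\eqref{system}. The means of the continuity equation and of Eqs.\,\eqref{two2}--\eqref{two3} give Eqs.\,\eqref{Mn} and \eqref{Mc}.

The exact identity $Du'+b\nu\psi'=\ep\mathcal{W}_2$ implies, as in the proof of Lemma \ref{lem:wave},
\begin{equation}\label{solv}
\av{\nu\cdot\mathcal{W}_2}=0,\qquad \av{\mathcal{W}_{2\perp}/D}=0 .
\end{equation}
If $d=1$ the first relation is Eq.\,\eqref{Mp}. If $d\geq2$, put $h=w/\kappa$. Then $u=p+kh$, and Eq.\,\eqref{bern} gives $\frac12|u|^2-b\psi/\kappa=K+\omega h$. Insert this in Eq.\,\eqref{W}, writing $u_j\partial_ju_i=\frac12\partial_i|u|^2+(\partial_ju_i-\partial_iu_j)u_j$. Since $k$ is curl-free and satisfies Eq.\,\eqref{Mk}, the result is
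\[
\mathcal{W}_2=\partial_tp+\nabla K-bE+\Xi u+k\,(\partial_th+u\cdot\nabla h)+D\,\nabla h .
\]
Because $\av{h}=0$, the second relation in \eqref{solv} is the transverse part of Eq.\,\eqref{Mp}. In the first relation, the last two terms contribute $\kappa\av{h\,k\cdot\nabla h}-\kappa^2\av{h\,\nu\cdot\nabla h}=0$. Also $\nu\cdot\Xi p=\nu\cdot\Xi V$, since $\Xi$ is skew and $V-p$ is parallel to $\nu$. This gives the longitudinal part of Eq.\,\eqref{Mp}.

Conservation of action follows from conservation of energy. Equations \eqref{two1} imply the exact identity
\[
\DD_t\big(\tfrac12\mm{\rho|u|^2}+\tfrac12|e|^2\big)+\DD\cdot\tfrac12\mm{\rho u|u|^2}=e\cdot J .
\]
The right side is zero if $d=1$ and equals $-\DD\cdot(\varphi J)$ if $d\geq2$. Average over $\theta$ and divide by $\ep$. At leading order, Eqs.\,\eqref{rid}, \eqref{bern}, and \eqref{ru2} give $J=\av{j}+\kappa\mm{br\,p_\perp}$ and
\[
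\tfrac12\mm{\av{\rho u|u|^2}}=\mm{nVK}+\omega G+\mm{b\av{r\psi}p_\perp},\qquad
\av{\varphi J}=P\av{j}-\mm{b\av{r\psi}p_\perp}\quad(d\geq2).
\]
The mean current is divergence-free, and if $d=1$ then $\av{j}=p_\perp=0$. In both cases,
\[
\partial_tH+\nabla\cdot(\mm{nVK}+\omega G)=E\cdot\av{j} .
\]
On the other hand, Eq.\,\eqref{first} and Eqs.\,\eqref{Mn}--\eqref{Mk} give
\[
\partial_tH=-\nabla\cdot\mm{nVK}+E\cdot\av{j}+\omega\,\partial_tA-G\cdot\nabla\omega .
\]
Comparing the two yields $\omega\,(\partial_tA+\nabla\cdot G)=0$, which is Eq.\,\eqref{MA}.

(C) Regard $\mm{bnV}$ as a function of $(n,p,k,A)$, and let $\mathsf{M}E$ be its derivative in the direction $\delta p=bE$. Differentiate the second constraint in \eqref{Mc} with respect to time and use Eqs.\,\eqref{Mn}--\eqref{MA}. This expresses $Q(\mathsf{M}E)$ in terms of $(n,p,k,A)$ and their spatial derivatives. At $\kappa=0$ one has $\mathsf{M}=\omega_p^2$. So $E\mapsto Q(\mathsf{M}E)$ is invertible at $t=0$, after reducing $\lambda_0$ if $d\geq2$. By induction, the initial data determine every time derivative of $(n,p,k,A,E)$ at $t=0$. An analytic solution is therefore unique.
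\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fail}]
The derivative $\partial_tS^\ep$ is bounded away from zero and $\partial_t^2S^\ep$ is bounded. Integration by parts in $t$ shows that every nonzero harmonic of $S^\ep/\ep$ tends weakly to zero. Continuous functions of the solution thus converge weakly to their phase averages, which proves the first claim.

Let $d=1$ and $\sigma_0=0$. Equation \eqref{VP} implies $\partial_t^2\mm{\rho^\ep}=\partial_x^2\big(\mm{\rho^\ep(u^\ep)^2}-\frac12(e^\ep)^2\big)$. The weak limit of this identity relates analytic functions, so it also holds at $t=0$. There Eq.\,\eqref{k0} gives $\mm{\av{\rho u^2}}=\mm{np^2}+\mathcal{E}$ and $\av{\psi'^2}=\mathcal{E}$. Hence
\begin{equation}\label{accel}
\partial_t^2\mm{n}=\partial_x^2\big(\mm{np^2}+\tfrac12\mathcal{E}\big)\qquad\text{at }t=0 .
\end{equation}
Solutions of Eq.\,\eqref{standard} satisfy $\partial_t^2\sum_s\int f_s\,dv=\partial_x^2\sum_s\int v^2f_s\,dv$. If $F_s$ or $\overline f_s$ satisfied this identity on a time interval, analyticity would extend it to $t=0$. Both families have total density $\mm{n}$, and their second moments at $t=0$ are $\mm{np^2}$ and $\mm{np^2}+\mathcal{E}$. Either way Eq.\,\eqref{accel} would force $\partial_x^2\mathcal{E}=0$. Since $\mathcal{E}$ is bounded, it would be constant.
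\end{proof}

\begin{remark}\label{rem:all}
For $d=1$ the action law extends to all orders in $\ep$. The operator $\DD_t$ is invertible, order by order, on mean-zero series. Let $\xi$ be the mean-zero solution of $\DD_t\xi=\widetilde{\rho u}$, which is the oscillating mass displacement. Equations \eqref{two1}--\eqref{two2} give $\widetilde\rho=-\DD\xi$ and $\widetilde e=-\mm{b\xi}$. Set $\mathcal{A}=-\mm{\av{u\,\xi'}}$. Then
\[
\ep\,\partial_t\mathcal{A}=\av{ee'}+\mm{\av{\xi'\,\DD(u^2/2)}}-\mm{\av{u\,(\rho u)'}}=\tfrac12\ep\,\partial_x\mm{\av{u^2\xi'}},
\]
because $\av{u(\rho u)'}=\frac12\av{\rho'u^2}=-\frac12\av{u^2\,\DD\xi'}$. At leading order $\xi'=-r$, so $\mathcal{A}=A+O(\ep)$.
\end{remark}

\section{Discussion}

The above analysis shows that the quasineutral limit with mobile ions retains a memory of the Langmuir oscillation. Wave action is conserved in the limit, as Ref.\,\onlinecite{BKMTT} anticipated, and its integral generates shifts of the phase under the bracket of Proposition \ref{prop:ham}. By Eq.\,\eqref{rid}, $kA=\mm{nV-np}$. The wave momentum $kA$ thus measures the failure of weak limits to commute with the product $\rho^\ep u^\ep$. The standard quasineutral model describes the invariant set $A=0$.

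Finite-dimensional averaging would not give the right answer here. It suggests keeping $k=0$ and using the Hamiltonian density $\frac12\mm{np^2}+\omega_pA$. The resulting value of $\partial_t^2\mm{n}$ differs from Eq.\,\eqref{accel} by $\partial_x(A\,\partial_x\omega_p)$, already at $t=0$. The reason is that $k=-t\,\partial_x\omega_p+O(t^2)$ does not vanish with $\ep$. Wherever $kA\neq0$, the densities oscillate with order-one amplitude at wavelength $O(\ep)$, and no translation in velocity can remove that oscillation.

The results are local in time, and they assume bounded velocities and analyticity in space. Proposition \ref{prop:shadow} does allow non-analytic perturbations of size $\exp(-c_0/\ep)$ for any $c_0>0$, with $T$ depending on $c_0$. Bounded velocities keep every particle slower than the wave. Maxwellian tails, or times long enough for the phase speed to reach the particle speeds, would introduce trapping and Landau damping. Wave action should not be expected to be conserved then.

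For $d\geq2$, Theorem \ref{thm:train} constructs solutions from wavetrain data whose higher-order corrections are prepared. It does not cover general $\ep$-independent data. For those the fast motion is governed by the nonlocal operator $Q\omega_p^2Q$, and the polarization $k/|k|$ degenerates at critical points of the density. Nonlocality also appears on the circle if the mean field is constrained to vanish and the data have no symmetry. Extending Theorem \ref{thm:slab} to these cases remains open.

\section*{Data Availability Statement}
No data were created or analyzed in this work.

\end{document}
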